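\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,times}
\newcommand{\T}{{\mathrm{\scriptscriptstyle T}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{theorem}{Theorem}
\newtheorem{algo}{Algorithm}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\theoremstyle{definition}
\newtheorem{remark}{Comment}[section]

\title[Efficient Post Selection Inference]{Efficient Post Selection Inference When the Nuisance Function Cannot Be Estimated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how precisely a treatment coefficient can be estimated when the nuisance part of the outcome equation is too complex to be estimated consistently. The treatment equation is known or sufficiently sparse. Under regularity conditions, a function of the untreated outcomes is attainable as the reciprocal of a uniformly valid standard error if and only if it obeys an isoperimetric inequality in $\RR^n$. The method yields two exact efficiency bounds. With standard normal errors and an arbitrary nuisance class that permits root-$n$ estimation, the effective sample size is, under a continuity condition, $n$ minus the minimax risk of the class. When $s$ out of $p\gg s$ controls matter and $s\log(p/s)/n\to R$, the oracle variance multiplied by $e^{2R}$ is attainable for every design, and this factor cannot be improved for normal designs and errors. A version based on absolute deviations needs only a first moment.
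\end{abstract}

\maketitle

\section{Introduction}

We study observations that follow the pair of equations
\begin{equation}\label{model}
y_i=d_i\alpha_0+u_i,\qquad d_i=m_i+v_i\qquad(i=1,\dots,n),
\end{equation}
in which $d_i$ is a treatment and $\alpha_0$ is the target. The untreated outcome is typically $u_i=g(x_i)+\epsilon_i$, for controls $x_i\in\RR^p$ and an error $\epsilon_i$ with variance $\sigma^2$, and $m_i=E(d_i\mid x_i)$. Given the controls and errors, the $v_i$ are independent with mean zero and unit variance. In the leading case $g(x_i)=x_i^\T\beta_0$ and $m_i=x_i^\T\theta_0$, where $\beta_0$ has $s$ and $\theta_0$ has $s_d$ non-zero components.

Belloni, Chernozhukov and Kato \cite{BCK} showed that an orthogonal median regression score gives uniformly valid inference on $\alpha_0$ when $(s\vee s_d)^3\log^3p=o(n)$. Their asymptotic variance is the same as if $g$ were known; see also \cite{ZZ,DML}. For normal designs, later work obtained the oracle variance for $s$ almost as large as $n/\log p$, provided that the treatment equation is known or very sparse \cite{JM,BZ22}. In all these results $g$ can be estimated consistently, so not knowing it costs nothing to first order.

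This is no longer so when $s\log(p/s)$ is comparable to $n$. The rate $n^{-1/2}$ survives for coefficient vectors of bounded norm \cite{BFZ}, and the variances of many particular estimators have been computed in regimes where $g$ cannot be learned \cite{EK,Wager,CJN,LBE,BSZ}. We ask what the best possible variance is, for the sparse model and for any other description of the nuisance. To our knowledge no general answer has been available.

We condition on the controls and errors, so that $u=(u_1,\dots,u_n)^\T$ is an unknown point of $\RR^n$. No estimator is accurate at every $u$, and a model is a choice of where to be accurate. We express this choice through a \emph{precision function} $\lambda_n$ on $\RR^n$, and ask for an estimator whose standard error at $u$ is at most $1/\{n^{1/2}\lambda_n(u)\}$. Our main result is that, under regularity conditions, such an estimator exists if and only if
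\begin{equation}\label{iso}
\int_A\lambda_n\le n^{-1/2}\per(A)+o(1)\vol(A)\quad\text{uniformly over sets }A\subset\RR^n,
\end{equation}
where $\per$ and $\vol$ denote surface area and volume.

To see why, take a vector field $z:\RR^n\to\RR^n$ with $\|z\|\le1$ and consider the estimating equation
\begin{equation}\label{ee}
v^\T z(y-\alpha d)=0.
\end{equation}
At $\alpha_0$ its left side has mean zero and variance at most one. Its slope is about $-\dv z(u)$, so the standard error is at most about $1/\dv z(u)$. The divergence theorem gives $\int_A\dv z\le\per(A)$, and by duality this is the only constraint on the divergence. We show that every such field, however irregular, can be turned into an asymptotically normal estimator without sample splitting, and that no other estimator does better.

The second set of results makes the bound explicit. Combining (\ref{iso}) with the classical isoperimetric inequality gives one estimator whose asymptotic variance is at most
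\begin{equation}\label{oracle}
\min_{T}\ \binom{p}{|T|}^{2/n}\ \min_{\operatorname{supp}(\beta)\subset T}\ \frac1n\sum_{i=1}^n(u_i-x_i^\T\beta)^2,
\end{equation}
where $T$ ranges over sets of controls with $|T|=o(n)$ and $\log\binom p{|T|}=O(n)$. This holds whenever (\ref{oracle}) stays away from zero and infinity, with no model for $u$ and no bound on $\beta$. In the sparse model with $p/s\to\infty$ and $s\log(p/s)/n\to R$ it gives the variance
\begin{equation}\label{price}
\sigma^2e^{2R},
\end{equation}
and we prove that this is the efficiency bound for normal designs and errors. The regime is not remote. With the dimensions $n=250$, $p=300$ and $s=10$ simulated in \cite{BCK}, the factor $\binom ps^{2/n}$ is about $1.4$. For normal errors and an arbitrary nuisance class whose minimax prediction risk is $n\rho$, the efficiency bound is
\begin{equation}\label{dof}
\sigma^2/(1-\rho/\sigma^2).
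\end{equation}
This extends the degrees of freedom $n-p$ of least squares to nonlinear classes.

Several ingredients have precedents. Equations like (\ref{ee}), whose validity rests on the treatment equation alone, go back to \cite{RMN,Rosenbaum}. The duality between flows and cuts is due to Strang \cite{Strang}. Least favourable distributions that minimize Fisher information appear in \cite{Huber,Bickel}, and (\ref{dof}) is a quantitative counterpart of the link between efficiency and consistent nuisance estimation found in \cite{Klaassen}. Our variance calculation is a discrete form of the second-order Stein formula \cite{BZ21}; see \cite{CSA} for a related use of stability in place of sample splitting. Verzelen \cite{Verzelen} showed that minimax risks in sparse regression can grow exponentially in $s\log(p/s)/n$, with unspecified constants. The constant in (\ref{price}) matches the all-or-nothing threshold of \cite{RXZ}, and our least favourable prior is a superposition code of \cite{JB}.

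Throughout, $\|\cdot\|$ and $\|\cdot\|_\infty$ are the Euclidean and maximum norms, and $\|w\|_{r,n}=(n^{-1}\sum_i|w_i|^r)^{1/r}$. Thus $\|w\|_{1,n}\le\|w\|_{2,n}$. The symbol $\xi$ denotes a standard normal vector in $\RR^n$, independent of everything else, and $\Phi$ is the standard normal distribution function. The constant $C_1$ is given, while $c$ and $C$ are positive constants that do not depend on $n$ and may change between occurrences.

\section{The Method, Conditions, and Results}

\subsection{The method}
Let $\alpha_0$ lie in a fixed bounded interval $\A$ of positive length. Let $\hat m$ be an estimator of $m$, computed from $d$ and the controls, whose error is likely to lie in a known compact set $\mathcal D_n\subset\RR^n$. Let $\mathcal K_n$ be the convex hull of $\pm\mathcal D_n$ and the signed coordinate vectors.

\begin{algo}
The inputs are a Borel field $z$ with $\|z\|\le1$, a bandwidth $\eta$, and a slowly diverging number $L\le\log n$.

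\emph{Step} (i). Orthogonalize. Let $z^\circ(w)$ be the Euclidean projection of $z(w)$ on
\[
\mathcal C=\{a\in\RR^n:a^\T\delta\le1/L\text{ for all }\delta\in\mathcal K_n\}.
\]

\emph{Step} (ii). Smooth. Put $Z_\eta(w)=E\{z^\circ(w+\eta\xi)\}$ and
\[
S_\eta(\alpha)=(d-\hat m)^\T Z_\eta(y-\alpha d),\qquad D_\eta(\alpha)=(\dv Z_\eta)(y-\alpha d).
\]

\emph{Step} (iii). Unless a pilot estimator $\tilde\alpha$ is supplied, use the large bandwidth $L$ to define
\[
\tilde\alpha=\inf\A+\int_\A1\{S_L(\alpha)>0\}\,d\alpha .
\]

\emph{Step} (iv). With $b=L^2n^{-1/2}$, report
\[
\check\alpha=\frac1{2b\bar D}\int_{\tilde\alpha-b}^{\tilde\alpha+b}\{\alpha D_\eta(\alpha)+S_\eta(\alpha)\}\,d\alpha,\qquad
\bar D=\frac1{2b}\int_{\tilde\alpha-b}^{\tilde\alpha+b}D_\eta(\alpha)\,d\alpha,
\]
or $\check\alpha=\tilde\alpha$ if $\bar D=0$.
\end{algo}

Step (i) takes the place of Neyman's orthogonalization. It limits the effect of $\hat m-m$ on the score to $1/L$.

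\subsection{Regularity conditions}
The first condition concerns only the treatment equation.

\begin{condition}\label{c1}
(i) The $v_i$ are independent, with $E(v_i)=0$, $E(v_i^2)=1$ and $E\exp(v_i^2/C_1)\le2$. (ii) The vector $m$ belongs to a non-empty set $\mathcal M_n$ on which $\|m\|_{2,n}\le C_1$. Uniformly over this set $\pr(\hat m-m\in\mathcal D_n)\to1$, and
\[
W_n=E\Big(\max_{\delta\in\mathcal K_n}\delta^\T\xi\Big)=o(n^{1/2}).
\]
\end{condition}

In a randomized experiment $m$ is known and $\mathcal D_n=\{0\}$. In the sparse model, suppose that $p\ge n$ and that the design matrix $X$ has normalized columns and restricted eigenvalues bounded below. The lasso then permits $\mathcal D_n=\{X\delta:\sum_j|\delta_j|\le Cs_d(n^{-1}\log p)^{1/2}\}$ \cite{BRT}. Hence $W_n\le Cs_d\log p$, and the requirement is
\begin{equation}\label{sd}
s_d\log p=o(n^{1/2}).
\end{equation}
Some condition of this kind is needed, since the rate $n^{-1/2}$ is in general lost when both $s\log p$ and $s_d\log p$ are of larger order than $n^{1/2}$ \cite{CG,JM}. Known unequal variances of the $v_i$ reduce to part (i) by rescaling the observations.

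\begin{condition}\label{c2}
For all $w,w'\in\RR^n$: (i) $0\le\lambda_n(w)\le C_1$ and $|\lambda_n(w)-\lambda_n(w')|\le C_1\|w-w'\|_{2,n}$; (ii) $\lambda_n(w)>0$ and $1/\lambda_n(w')\le C_1\{1/\lambda_n(w)+\|w-w'\|_{2,n}\}$.
\end{condition}

Both parts hold, for a suitable $C_1$, if $1/\lambda_n$ is Lipschitz for $\|\cdot\|_{2,n}$ and bounded away from zero. Part (ii) serves only to construct the pilot estimator.

\subsection{Results}
An estimator $\check\alpha$ \emph{attains} $\lambda_n$ if, for all $\delta>0$, all $t>0$ and both signs,
\begin{equation}\label{attain}
\limsup_{n\to\infty}\ \sup_{\alpha_0\in\A,\ m\in\mathcal M_n,\ u:\lambda_n(u)\ge\delta}\pr\{\pm n^{1/2}\lambda_n(u)(\check\alpha-\alpha_0)\ge t\}\le1-\Phi(t).
\end{equation}
In words, normal critical values are uniformly valid. A \emph{pilot} is an estimator that is $n^{1/2}$-consistent uniformly over each of the parameter sets in (\ref{attain}). Define the isoperimetric excess
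\[
\Delta(\lambda)=\sup_A\frac{\int_A\lambda-n^{-1/2}\per(A)}{\vol(A)},
\]
where $A$ ranges over non-empty bounded open subsets of $\RR^n$ with smooth boundary.

\begin{theorem}\label{t1}
Suppose that Conditions \ref{c1} and \ref{c2}(i) hold. Then $\lambda_n$ is attainable if and only if $\Delta(\lambda_n)\to0$ and a pilot exists. If Condition \ref{c2}(ii) also holds, then
\[
\lambda_n\text{ is attainable}\quad\text{if and only if}\quad\Delta(\lambda_n)\to0 .
\]
An attainable $\lambda_n$ is attained by Algorithm 1 with suitable inputs. Uniformly over the parameter sets in (\ref{attain}), that estimator obeys
\begin{equation}\label{linear}
n^{1/2}\lambda_n(u)(\check\alpha-\alpha_0)=\sum_{i=1}^n\zeta_iv_i+o_P(1)
\end{equation}
for a non-random $\zeta=\zeta(u,m)$ with $\|\zeta\|\le1$ and $\|\zeta\|_\infty\to0$.
\end{theorem}

The necessity part applies to all estimators, including those that know $m$ and the law of $v$. By (\ref{linear}), our estimator is asymptotically normal. It also gives confidence regions.

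\begin{corollary}\label{cor}
Let $\lambda_n$ be attainable, take the inputs of Theorem \ref{t1}, and put $c_\gamma=\Phi^{-1}(1-\gamma/2)$ for $0<\gamma<1$. The interval $[\check\alpha\pm c_\gamma n^{-1/2}/\lambda_n(y-\check\alpha d)]$ has coverage at least $1-\gamma-o(1)$, uniformly over the parameter sets in (\ref{attain}). The region $\{\alpha:|S_\eta(\alpha)|\le c_\gamma\}$ has the same property uniformly over all $u\in\RR^n$.
\end{corollary}

\begin{remark}
Suppose that the model is a set $\mathcal U_n\subset\RR^n$, with $\delta$-neighbourhood $\mathcal U_n^\delta$ for $\|\cdot\|_{2,n}$. Let $\mathrm{Ch}(\mathcal U)=\inf_{A\subset\mathcal U}\per(A)/\vol(A)$ be the Cheeger constant. Apply Theorem \ref{t1} to $\lambda_n=\kappa\{1-\mathrm{dist}(\cdot,\mathcal U_n)/\delta\}_+$. Given a pilot, the constant precision $\kappa$ is attainable on $\mathcal U_n$ if $\liminf n^{-1/2}\mathrm{Ch}(\mathcal U_n^\delta)\ge\kappa$. It is attainable on $\mathcal U_n^\delta$ only if $\liminf n^{-1/2}\mathrm{Ch}(\mathcal U_n)\ge\kappa$. Up to an arbitrarily small enlargement, the best standard error is therefore the reciprocal of the Cheeger constant of the nuisance set.
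\end{remark}

\subsection{Selection among exponentially many models}
Let $H_1,\dots,H_M$ be subspaces of $\RR^n$ whose largest dimension is $o(n)$. Let their penalties satisfy $0\le\ell_j\le C_1n$ and $\sum_je^{-\ell_j}\le1$. Put $\omega_1=(2e/\pi)^{1/2}$ and $\omega_2=1$.

\begin{theorem}\label{t2}
Suppose that Condition \ref{c1} holds. Fix $r\in\{1,2\}$ and $c_0>0$, and let
\[
\sigma_n(u)=c_0\vee\Big(\omega_r\min_{j\le M}\ e^{\ell_j/n}\min_{g\in H_j}\|u-g\|_{r,n}\Big).
\]
Then $\lambda_n=1/\sigma_n$ is attainable.
\end{theorem}

For (\ref{oracle}), take $r=2$ and give the span of the controls in $T$ the penalty $\log\binom p{|T|}+\log n$. The case $r=1$ measures fit by the least absolute deviation criterion. Since $u$ is fixed, the errors may be dependent or heteroscedastic, and all the models may be misspecified.

\section{Efficiency bounds in models with independent errors}

Now let $u=g+\epsilon$, where the $\epsilon_i$ are independent, identically distributed and independent of $v$. We assume Condition \ref{c1} and $0\in\mathcal M_n$. Probabilities are no longer conditional on $\epsilon$. A \emph{variance} $V$ is attainable if some estimator satisfies
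\[
\limsup_{n\to\infty}\ \sup_{\alpha_0,g,m}\ \pr\{\pm n^{1/2}(\check\alpha-\alpha_0)\ge tV^{1/2}\}\le1-\Phi(t)\qquad(t>0).
\]
This covers every estimator for which $n^{1/2}(\check\alpha-\alpha_0)\to N(0,V)$ uniformly. The \emph{efficiency bound} is the infimum of the attainable variances.

For arbitrary non-empty sets $\mathcal G_n\subset\RR^n$, define the limiting minimax risk
\[
\rho(\sigma)=\limsup_{n\to\infty}\ \inf_{\hat g}\sup_{g\in\mathcal G_n}E\|\hat g(g+\sigma\xi)-g\|_{2,n}^2\le\sigma^2 .
\]
This function is non-decreasing, so it is continuous at all but countably many $\sigma$.

\begin{theorem}\label{t3}
Let $g\in\mathcal G_n$ and $\epsilon_i\sim N(0,\sigma^2)$. The efficiency bound is at least $\sigma^4/\{\sigma^2-\rho(\sigma)\}$. It equals this value if $\rho$ is right-continuous at $\sigma$ and some estimator of $\alpha_0$ is uniformly $n^{1/2}$-consistent.
\end{theorem}

For the sparse model, neither a pilot nor continuity needs to be assumed.

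\begin{theorem}\label{t4}
Let $g=X\beta_0$, where $\beta_0$ is any vector with at most $s$ non-zero components. Suppose that $p/s\to\infty$ and $s\log(p/s)/n\to R\in[0,\infty)$, and that the errors have a fixed non-degenerate law.

(i) For every $X$, the variances $e^{2R}E(\epsilon_i^2)$ and $(2e/\pi)e^{2R}(E|\epsilon_i|)^2$ are attainable when finite.

(ii) Suppose that $R=0$ and $E|\epsilon_i|<\infty$. Let $\psi$ be bounded with two bounded derivatives, and let $E\psi'(\epsilon_i)$ and $E\psi^2(\epsilon_i)$ be positive. For every $X$, the variance $E\psi^2(\epsilon_i)/\{E\psi'(\epsilon_i)\}^2$ is attainable.

(iii) Suppose that $\epsilon_i\sim N(0,\sigma^2)$, that $\log p=o(n)$, and that $X$ has independent standard normal entries, independent of $(\epsilon,v)$. Then the efficiency bound is $\sigma^2e^{2R}$.
\end{theorem}

In the setting of part (iii), the oracle variance is thus attainable only when $s\log(p/s)=o(n)$, but a finite variance is attainable for every finite $R$. The proof also shows that the limiting minimax prediction risk is at least $\sigma^2(1-e^{-2R})$. Hence $g$ cannot be estimated consistently when $R>0$.

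Suppose that the errors have a bounded density $f$, continuous and positive at zero. Taking $\psi(t)=\tanh(t/a)$ with small $a$ in part (ii) approaches the variance $1/\{4f^2(0)\}$ of \cite{BCK} as closely as desired. The growth conditions are now (\ref{sd}) and $s\log(p/s)=o(n)$.

\begin{remark}
These results concern statistical possibility. The field $z$ comes from a duality argument, and we do not claim that Algorithm 1 can be run in polynomial time. Unlike \cite{BCK}, we treat a single target, and we require sub-Gaussian treatment residuals with known variances.
\end{remark}

\appendix

\section{Auxiliary results}

We use the mean central limit theorem \cite{Goldstein}. Under Condition \ref{c1}(i) it implies that, for every $a\in\RR^n$ and every $1$-Lipschitz $F$,
\begin{equation}\label{clt}
|EF(a^\T v)-EF(a^\T\xi)|\le C\|a\|_\infty .
\end{equation}

\subsection{The isoperimetric excess}
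A \emph{test function} is a non-negative, compactly supported function $\varphi$ of bounded variation, and $\int\|\nabla\varphi\|$ denotes its total variation.

\begin{lemma}\label{l1}
Let $\lambda,\lambda_1,\dots,\lambda_M$ be functions on $\RR^n$ satisfying Condition \ref{c2}(i).

(i) $\Delta(\lambda)$ is non-negative and is the least $\Delta$ such that, for all test functions,
\begin{equation}\label{func}
\int\lambda\varphi\le n^{-1/2}\int\|\nabla\varphi\|+\Delta\int\varphi .
\end{equation}

(ii) There is a Borel field $z$ with $\|z\|\le1$ whose distributional divergence is a function satisfying $|n^{-1/2}\dv z-\lambda|\le\Delta(\lambda)$.

(iii) If (\ref{func}) holds whenever $\varphi$ is supported in some $\|\cdot\|_{2,n}$-ball of radius $K$, then $\Delta(\lambda)\le\Delta+1/K$.

(iv) $\Delta(\max_j\lambda_j)\le\max_j\Delta(\lambda_j)+C(n^{-1}\log M)^{1/2}$.
\end{lemma}

\begin{proof}
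(i) Large balls show that $\Delta(\lambda)\ge0$. For smooth $\varphi$, apply the definition to the sets $\{\varphi>t\}$, which are smooth for almost every $t$, and integrate by the coarea formula. Mollification extends the inequality to all test functions, and indicators give the converse.

(ii) Let $\varphi\in C_c^\infty$ have arbitrary sign. By (\ref{func}) applied to $|\varphi|$, the linear functional
\[
(n^{-1/2}\nabla\varphi,\ \Delta(\lambda)\varphi)\longmapsto\int\lambda\varphi
\]
has norm at most one on a subspace of $L^1(\RR^n;\RR^n)\oplus_1L^1(\RR^n)$. The Hahn--Banach theorem provides $z$ and $k$, with $\|z\|\le1$ and $|k|\le1$, such that $\int\lambda\varphi=-n^{-1/2}\int z^\T\nabla\varphi+\Delta(\lambda)\int k\varphi$. That is, $n^{-1/2}\dv z=\lambda-\Delta(\lambda)k$.

(iii) Let $B$ be the ball of radius $K$ about zero, so that $\per(B)/\vol(B)=n^{1/2}/K$. For smooth $\varphi$, apply (\ref{func}) to $\varphi1_{w+B}$ and integrate over $w$. The total variations integrate to at most $\vol(B)\int\|\nabla\varphi\|+\per(B)\int\varphi$. Divide by $\vol(B)$.

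(iv) Let $M\ge2$ and $\chi_j=e^{\tau\lambda_j}/\sum_ke^{\tau\lambda_k}$. Then $\sum_j\chi_j\lambda_j\ge\max_j\lambda_j-\tau^{-1}\log M$ and $\sum_j\|\nabla\chi_j\|\le2C_1\tau n^{-1/2}$. Apply (\ref{func}) to each pair $(\lambda_j,\varphi\chi_j)$, sum over $j$, and take $\tau=(n\log M)^{1/2}$.
\end{proof}

\subsection{A testing inequality}

\begin{lemma}\label{l2}
Suppose that Condition \ref{c1}(i) holds. Let $u$ be drawn, independently of $v$, from a density $q$ with integrable gradient. For $t>0$, the total variation distance between the laws of $(y,d)$ at $\alpha$ and at $\alpha+tn^{-1/2}$ is at most
\[
\frac{t}{(2\pi n)^{1/2}}\Big(\int\|\nabla q\|+C\int\|\nabla q\|_\infty+C\int|m^\T\nabla q|\Big).
\]
\end{lemma}

\begin{proof}
Given $d$, the two laws of $y$ are translates of $q$ that differ by $tn^{-1/2}d$. Their distance is at most $2^{-1}tn^{-1/2}\int|d^\T\nabla q|$. By (\ref{clt}), $E|a^\T v|\le(2/\pi)^{1/2}\|a\|+C\|a\|_\infty$.
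\end{proof}

\subsection{An expansion for smoothed fields}
Put $\Gamma=\{\sum_i\exp(v_i^2/C_1)\}^{1/2}$, so that $E(\Gamma^2)\le2n$.

\begin{lemma}\label{l3}
Suppose that Condition \ref{c1}(i) holds. Let $\|z^\circ\|\le1$ and $Z(w)=E\{z^\circ(w+\eta\xi)\}$. Fix $w$ and $t$ with $|t|\le c\eta$, and put $\bar Z=E\{Z(w+tv)\}$. Then
\[
v^\T Z(w+tv)=v^\T\bar Z+t(\dv Z)(w+tv)+N+Q,
\]
where $E(N^2)\le Cn^{1/4}(t/\eta)^2$ and $|Q|\le C\Gamma(t/\eta)^2$. The constants depend only on $C_1$.
\end{lemma}

\begin{proof}
Write $a=t/\eta$, $Y=Z(w+tv)-\bar Z$ and $G=z^\circ(w+tv+\eta\xi)$. Let $v'$ be an independent copy of $v$. A superscript $(i)$ means that $v_i$ is replaced by $v_i'$, and $E_i$ integrates over $v_i$ only. Put $b_i=a(v_i'-v_i)$ and $\Lambda_i=\exp(b_i\xi_i-b_i^2/2)$. Shifting the normal density gives
\begin{equation}\label{shift}
Y^{(i)}-Y=E_\xi\{G(\Lambda_i-1)\}.
\end{equation}
Given $(v,v')$, the variables $\Lambda_i-1$ are orthogonal with second moments $e^{b_i^2}-1$. Bessel's inequality and $\|G\|\le1$ yield $\sum_i\|Y^{(i)}-Y\|^2\le\max_i(e^{b_i^2}-1)$. Let $\mu=\|v\|_\infty\vee\|v'\|_\infty$. For $|a|\le c$,
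\begin{equation}\label{bessel}
E\Big\{(1+\mu^2)\sum_i\|Y^{(i)}-Y\|^2\Big\}\le Ca^2E\exp\{\mu^2/(4C_1)\}\le Ca^2(4n)^{1/4}.
\end{equation}
The Efron--Stein inequality now gives $E\|Y\|^2\le Ca^2n^{1/4}$.

Let $N_i=v_iY_i-E_i(v_iY_i)$ and $N=\sum_iN_i$. Since $Y^{(i)}$ is independent of $v_i$,
\[
E(N_i^2)\le E(v_i^2Y_i^2)\le2E(Y_i^2)+2E\{v_i^2(Y_i-Y_i^{(i)})^2\}.
\]
For $i\ne j$, the identities $E_iN_i=E_jN_j=0$ imply
\[
E(N_iN_j)=E\{(N_i-N_i^{(j)})(N_j-N_j^{(i)})\}.
\]
Moreover $E(N_i-N_i^{(j)})^2\le E\{v_i^2(Y_i-Y_i^{(j)})^2\}$. Bound each product by half the sum of the squares, sum over $i$ and $j$, and use (\ref{bessel}). This proves the bound on $E(N^2)$.

It remains to expand $\sum_iE_i(v_iY_i)$. Write $\Lambda_i=1+b_i\xi_i+r_i$. By (\ref{shift}) and $E_{v'}(v_i'b_i)=a$,
\[
\sum_iE_i(v_iY_i)=\sum_iE_{v'}\{v_i'(Y_i^{(i)}-Y_i)\}=aE_\xi(G^\T\xi)+E_\xi\sum_iG_iE_{v'}(v_i'r_i).
\]
The first term on the right equals $t(\dv Z)(w+tv)$. Call the second $Q$. By the Cauchy--Schwarz inequality,
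\[
Q^2\le\sum_iE_{v'}E_\xi(r_i^2)=\sum_iE_{v'}(e^{b_i^2}-1-b_i^2)\le Ca^4\Gamma^2 .\qedhere
\]
\end{proof}

\subsection{Properties of Algorithm 1}

\begin{lemma}\label{l4}
Suppose that Condition \ref{c1} holds, $L\to\infty$ and $L\le\log n$.

(i) For all $w$ and $\eta$, we have $\|Z_\eta(w)\|\le1$, $Z_\eta(w)\in\mathcal C$ and
\[
\big|\dv Z_\eta(w)-\eta^{-1}E\{\xi^\T z(w+\eta\xi)\}\big|\le LW_n/\eta .
\]

(ii) Let $\eta\ge1/L$. There is a non-random $\zeta=\zeta(u,m)$ with $\|\zeta\|\le1$ and $\|\zeta\|_\infty\le1/L$ such that
\[
\bar D(\check\alpha-\alpha_0)=v^\T\zeta+o_P(1)
\]
on the event $\{|\tilde\alpha-\alpha_0|\le L^{3/2}n^{-1/2},\ \bar D\ne0\}$, uniformly in $\alpha_0$, $m$ and $u\in\RR^n$.
\end{lemma}

\begin{proof}
(i) The set $\mathcal C$ is closed and convex and contains zero, which gives the first two claims. By the defining property of a projection,
\[
\max_{a\in\mathcal C}a^\T(z-z^\circ)=(z^\circ)^\T(z-z^\circ)\le\|z\|^2/4\le1 .
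\]
Since $L\mathcal C$ is the polar of $\mathcal K_n$, the bipolar theorem gives $z-z^\circ\in L\mathcal K_n$. The last claim follows from $\dv Z_\eta(w)=\eta^{-1}E\{\xi^\T z^\circ(w+\eta\xi)\}$.

(ii) Put $t=\alpha_0-\alpha$, so that $y-\alpha d=(u+tm)+tv$. Apply Lemma \ref{l3} at $w=u+tm$. On the event $\hat m-m\in\mathcal D_n$, part (i) gives
\begin{equation}\label{score}
|S_\eta(\alpha)-tD_\eta(\alpha)-v^\T\bar Z_t|\le|N_t|+|Q_t|+1/L,
\end{equation}
where $\bar Z_t\in\mathcal C$ is non-random and $\|\bar Z_t\|\le1$. The quantity $\bar D(\check\alpha-\alpha_0)$ is the average of $S_\eta-tD_\eta$ over the window $[\tilde\alpha\pm b]$, which is contained in $\{|t|\le2b\}$. On the latter set
\[
E|N_t|+E|Q_t|\le C(L^3n^{-3/8}+L^6n^{-1/2}).
\]
Hence the right side of (\ref{score}) averages to $o_P(1)$.

Let $\zeta=(2b)^{-1}\int_{-b}^b\bar Z_t\,dt$. Recentring the window at $\alpha_0$ changes the average of $v^\T\bar Z_t$ by at most
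\[
(2b)^{-1}(2|\tilde\alpha-\alpha_0|)^{1/2}\Big\{\int_{-2b}^{2b}(v^\T\bar Z_t)^2dt\Big\}^{1/2}=O_P(L^{-1/4}).
\]
Finally $\zeta\in\mathcal C$, so $\|\zeta\|_\infty\le1/L$.
\end{proof}

\section{Proofs for Section 2}

\subsection{Proof of Theorem \ref{t1}}
Step 1 proves necessity and Steps 2--4 prove sufficiency.

\textit{Step} 1. Suppose that $\check\alpha$ attains $\lambda_n$. It is then itself a pilot. To show that $\Delta(\lambda_n)\to0$, fix $\delta>0$ and $m\in\mathcal M_n$. Let $U$ have any Lipschitz density $q_0$ with compact support in $\{\lambda_n\ge2\delta\}$. All error terms in this step are uniform in $q_0$. Draw
\[
u=U+n^{-1/4}\xi+n^{1/4}\xi_0\,m/\|m\|,
\]
where $\xi_0$ is an independent standard normal variable and the last term is omitted if $m=0$. Differentiating each of the three factors of the convolution in turn shows that the density $q$ of $u$ satisfies
\[
\int\|\nabla q\|\le\int\|\nabla q_0\|,\qquad\int\|\nabla q\|_\infty\le n^{1/4}E\|\xi\|_\infty,\qquad\int|m^\T\nabla q|\le C_1n^{1/4}.
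\]
The last two bounds are $o(n^{1/2})$. Also $E\|u-U\|_{2,n}\le2n^{-1/4}$. Thus $\lambda_n(u)\ge\delta$ with probability $1-o(1)$, and $E\lambda_n(u)=\int\lambda_nq_0+o(1)$.

Fix $t>0$, and take two points of $\A$ at distance $tn^{-1/2}$. Consider the event that $\check\alpha$ exceeds their midpoint. By monotonicity, (\ref{attain}) holds uniformly over thresholds in compact subsets of $(0,\infty)$. The probabilities of this event at the two points therefore differ by at least
\[
E[2\Phi\{t\lambda_n(u)/2\}-1]-o(1)\ge t(2\pi)^{-1/2}\int\lambda_nq_0-Ct^3-o(1).
\]
Compare this with Lemma \ref{l2}, divide by $t$, and let $t\downarrow0$ after $n\to\infty$. We obtain
\begin{equation}\label{nec}
\int\lambda_nq_0\le n^{-1/2}\int\|\nabla q_0\|+o(1).
\end{equation}

Now let $\varphi$ be a smooth test function and $\chi=\min\{1,(\lambda_n/\delta-2)_+\}$. Then $\lambda_n\chi\ge\lambda_n-3\delta$ and $\|\nabla\chi\|\le C_1\delta^{-1}n^{-1/2}$. Applying (\ref{nec}) to $q_0\propto\varphi\chi$ yields (\ref{func}) with $\Delta=3\delta+o(1)$. This is also true, trivially, if $\varphi\chi=0$. As $\delta$ is arbitrary, $\Delta(\lambda_n)\to0$.

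\textit{Step} 2. Suppose that $\Delta(\lambda_n)\to0$. Take $z$ from Lemma \ref{l1}(ii). Let $L\to\infty$ so slowly that $L\le\log n$ and $L^3\{\Delta(\lambda_n)+n^{-1/2}W_n\}\to0$. Gaussian integration by parts and Lemma \ref{l4}(i) give
\begin{equation}\label{div}
n^{-1/2}\dv Z_\eta(w)=E\lambda_n(w+\eta\xi)+o(1/L),
\end{equation}
uniformly in $w\in\RR^n$ and $\eta\ge1/L$. From now on we fix $\delta>0$, assume $\lambda_n(u)\ge\delta$, and work on the event
\[
\Omega=\{\hat m-m\in\mathcal D_n,\ \|v\|_{2,n}\le2,\ \Gamma^2\le nL\},
\]
whose probability tends to one uniformly.

\textit{Step} 3. We show that, under Condition \ref{c2}(ii), the estimator in Step (iii) of the algorithm has error $O_P(Ln^{-1/2})$. Put $t=\alpha_0-\alpha$. By Jensen's inequality, for $\alpha\in\A$,
\[
E_\xi\lambda_n(y-\alpha d+L\xi)\ge\{C_1(1/\delta+|t|\,\|d\|_{2,n}+L)\}^{-1}.
\]
Hence (\ref{div}) gives $D_L(\alpha)\ge cn^{1/2}/L$ for large $n$. In (\ref{score}) with $\eta=L$, we have $|Q_t|\le Ct^2n^{1/2}L^{-3/2}$, which is negligible compared with $|t|D_L(\alpha)$. Thus $tS_L(\alpha)\le0$ implies
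\[
|v^\T\bar Z_t|+|N_t|+1\ge c|t|n^{1/2}/L .
\]
By Chebyshev's inequality this has probability at most $CL^2/(nt^2)+Cn^{-3/4}$. The error $|\tilde\alpha-\alpha_0|$ is at most the length of $\{\alpha\in\A:tS_L(\alpha)\le0\}$. Therefore
\[
E(|\tilde\alpha-\alpha_0|1_\Omega)\le\int\min\{1,CL^2/(nt^2)\}\,dt+Cn^{-3/4}\le CLn^{-1/2}.
\]

\textit{Step} 4. Take $\eta=1/L$, and use either the given pilot or the estimator of Step 3. In both cases $|\tilde\alpha-\alpha_0|\le L^{3/2}n^{-1/2}$ with probability tending to one. By (\ref{div}) and Condition \ref{c2}(i), $n^{-1/2}D_\eta(\alpha)=\lambda_n(u)+o(1)$ uniformly over $|\alpha-\alpha_0|\le2b$. Hence $n^{-1/2}\bar D=\lambda_n(u)+o_P(1)$. Lemma \ref{l4}(ii) gives (\ref{linear}), and (\ref{clt}) then gives (\ref{attain}). \qed

\subsection{Proof of Corollary \ref{cor}}
The first claim follows from (\ref{linear}) and $\lambda_n(y-\check\alpha d)=\lambda_n(u)+o_P(1)$. For the second, Lemma \ref{l4}(i) gives $|S_\eta(\alpha_0)-v^\T Z_\eta(u)|\le1/L$ when $\hat m-m\in\mathcal D_n$. Apply (\ref{clt}) with $a=Z_\eta(u)$. \qed

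\subsection{Proof of Theorem \ref{t2}}
The function $\sigma_n$ is at least $c_0$, and is Lipschitz for $\|\cdot\|_{2,n}$ with constant $\omega_re^{C_1}$. So Condition \ref{c2} holds with a larger constant, and it suffices to show that $\Delta(\lambda_n)\to0$.

Let $\nu_r$ be the volume of the unit ball of $\|\cdot\|_{r,n}$. Stirling's formula gives $\nu_2^{1/n}\to(2\pi e)^{1/2}$ and $\nu_1^{1/n}\to2e$, so $(\nu_r/\nu_2)^{1/n}\to\omega_r$. The isoperimetric inequality, in its Sobolev form \cite{FF}, states that
\begin{equation}\label{sob}
\|\varphi\|_{L^{n/(n-1)}}\le n^{-1/2}\nu_2^{-1/n}\int\|\nabla\varphi\| .
\end{equation}

Fix $K>0$ and $0<\delta<1$. Let $B$ be any $\|\cdot\|_{2,n}$-ball of radius $K$, and let $c_0\le\tau\le2/\delta$. Each point of $B$ with $\sigma_n\le\tau$ lies within $\|\cdot\|_{r,n}$-distance $\tau_j=\tau e^{-\ell_j/n}/\omega_r$ of some $H_j$. The points of $H_j$ within this distance of $B$ lie in a $\|\cdot\|_{r,n}$-ball of radius $K+\tau_j$. Since $\tau_j\ge c$, they are covered by $C^{\dim H_j}=e^{o(n)}$ such balls of radius $\delta\tau_j$. Therefore
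\[
\vol(B\cap\{\sigma_n\le\tau\})\le e^{o(n)}\nu_r\sum_j\{(1+\delta)\tau_j\}^n\le e^{o(n)}\nu_2\{(1+\delta)\tau\}^n .
\]
Cover $[c_0,1/\delta]$ by a bounded number of intervals whose endpoints have ratio $1+\delta$. Summing over these ranges of $\sigma_n$ gives
\[
\int_{B\cap\{\lambda_n\ge\delta\}}\lambda_n^n\le e^{o(n)}\nu_2(1+\delta)^{2n}.
\]
By H\"older's inequality and (\ref{sob}), for large $n$ every test function supported in $B$ satisfies
\[
\int\lambda_n\varphi\le(1+\delta)^3n^{-1/2}\int\|\nabla\varphi\|+\delta\int\varphi .
\]
Divide by $(1+\delta)^3$ and use $\lambda_n\le1/c_0$. Lemma \ref{l1}(iii) gives $\limsup\Delta(\lambda_n)\le\delta+3\delta/c_0+1/K$. Let $\delta\downarrow0$ and $K\uparrow\infty$. \qed

\section{Proofs for Section 3}

\subsection{A lower bound for normal errors}
Set $m=0$, draw $g$ from a prior, and let $q$ be the density of $u=g+\sigma\xi$. Write $J_n=\int\|\nabla q\|^2/q$. Then $\int\|\nabla q\|\le J_n^{1/2}$ and $\int\|\nabla q\|_\infty\le E\|\xi\|_\infty/\sigma$. If $V$ is attainable, the midpoint test and Lemma \ref{l2} give
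\[
2\Phi\{t/(2V^{1/2})\}-1\le t\liminf\{J_n/(2\pi n)\}^{1/2}.
\]
Letting $t\downarrow0$,
\begin{equation}\label{info}
1/V\le\liminf J_n/n .
\end{equation}
Since $\nabla\log q(u)=\{E(g\mid u)-u\}/\sigma^2$, we also have Brown's identity \cite{Brown},
\begin{equation}\label{brown}
J_n/n=\{\sigma^2-E\|g-E(g\mid u)\|_{2,n}^2\}/\sigma^4 .
\end{equation}
When $X$ is random, both formulas hold with $q$ and $E(g\mid u)$ conditional on $X$, and with $J_n$ averaged over $X$.

\subsection{Proof of Theorem \ref{t3}}
By the minimax theorem, the minimax risk over $\mathcal G_n$ is the supremum of the Bayes risks \cite{Johnstone}. The lower bound thus follows from (\ref{info}) and (\ref{brown}).

For the upper bound we may assume $\rho(\sigma)<\sigma^2$. Fix $\rho'\in(\rho(\sigma),\sigma^2)$. Put $\sigma_k^2=\sigma^2+k\eta^2$, with $\eta>0$ fixed so small that $\rho(\sigma_3)<\rho'$. All statements below are uniform over $g\in\mathcal G_n$.

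\textit{Step} 1. From $w\sim N(g,\sigma_1^2I)$ we construct a randomized estimator $\tilde g$ with $\|\tilde g-g\|_{2,n}^2\le\rho'+o_P(1)$.

Call an estimate \emph{good} if its squared $\|\cdot\|_{2,n}$-error is at most $\rho'$. By Markov's inequality, a nearly minimax estimator $\hat g$ for noise level $\sigma_3$ is good with probability at least $c$. The vectors $w'=w+\eta\xi$ and $w''=w-\sigma_1^2\xi/\eta$ are independent and normal with mean $g$. Form $n$ candidates $\hat g_j=\hat g(w'+\eta\xi^{j})$, using further independent standard normal vectors $\xi^j$.

Let $P(w')$ be the conditional probability that $\hat g_1$ is good. We use reverse hypercontractivity \cite{Borell}: if two standard normal vectors are jointly normal with cross-covariance $\varrho I$, $0<\varrho<1$, then two events of probability at least $a$, one depending on each vector, occur together with probability at least $a^{2/(1-\varrho)}$. Apply this, with $\varrho=\sigma_2/\sigma_3$, to $\{P(w')\le n^{-1/2}\}$ and $\{\hat g_1\text{ is good}\}$. Their intersection has probability at most $n^{-1/2}$, so the first event has probability $o(1)$. Hence some candidate is good with probability $1-o(1)$.

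Let $\tilde g$ be the candidate closest to $w''$. With probability $1-o(1)$,
\[
|(w''-g)^\T(\hat g_j-g)|\le C(\log n)^{1/2}\|\hat g_j-g\|\qquad(j=1,\dots,n).
\]
Expanding $\|w''-\hat g_j\|^2$ then gives $\|\tilde g-g\|\le\min_j\|\hat g_j-g\|+2C(\log n)^{1/2}$.

\textit{Step} 2. Let $z(w)$ be the average of $(w-\tilde g)/\|w-\tilde g\|$ over the randomization, with $0/0=0$. When $\|\tilde g-g\|<\|w-g\|$, the angle between $w-\tilde g$ and $w-g$ is acute and has sine at most $\|\tilde g-g\|/\|w-g\|$. Thus
\[
(w-g)^\T z(w)\ge n^{1/2}\{(\sigma_1^2-\rho')^{1/2}-o_P(1)\}.
\]
Now realize $w$ as $u+\eta\xi$, with a new $\xi$. Then $\xi=\eta(w-g)/\sigma_1^2+\xi^\perp$, where $\xi^\perp$ is centred, is independent of $w$, and has covariance at most $I$. Consequently
\[
\eta^{-1}E\{\xi^\T z(u+\eta\xi)\mid u\}=\sigma_1^{-2}E\{(w-g)^\T z(w)\mid u\}+O_P(1).
\]
Fix $0<\kappa<(\sigma_1^2-\rho')^{1/2}/\sigma_1^2$, and let $F_n$ be the set of $u$ where the left side is below $n^{1/2}\kappa$. The variables $n^{-1/2}(w-g)^\T z(w)$ are uniformly integrable, so $\pi_n=\sup_g\pr(u\in F_n)\to0$.

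\textit{Step} 3. Run Algorithm 1 with this $z$ and $\eta$ and the given pilot. For $|t|\le2b$ and $\|d\|_{2,n}\le C$, the shift $td$ has norm at most $CL^2$. A normal change of measure gives
\[
\pr(u+td\in F_n\mid d)\le\pi_n^{1/2}\exp(CL^4).
\]
Let $L\to\infty$ so slowly that this bound and $Ln^{-1/2}W_n$ tend to zero. Then $y-\alpha d$ lies outside $F_n$ for all but a fraction $o_P(1)$ of the window. Since $|D_\eta|\le n^{1/2}/\eta$ everywhere, Lemma \ref{l4}(i) gives $n^{-1/2}\bar D\ge\kappa-o_P(1)$.

Lemma \ref{l4}(ii) and (\ref{clt}), applied conditionally on $u$, show that the variance $\kappa^{-2}$ is attainable. It can be made arbitrarily close to $\sigma^4/\{\sigma^2-\rho(\sigma)\}$ by the choice of $\rho'$, $\eta$ and $\kappa$. \qed

\subsection{Proof of Theorem \ref{t4}}
The assumptions imply $s=o(n)$. Let the $H_j$ be the spans of the $M=\binom ps$ sets of $s$ columns of $X$, and take $\ell_j=\log M\le n\{R+o(1)\}$.

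\textit{Part} (i). For small $c_0$, the law of large numbers gives
\[
\sigma_n(u)\le c_0\vee(\omega_rM^{1/n}\|\epsilon\|_{r,n})\le\omega_re^R(E|\epsilon_i|^r)^{1/r}+o_P(1).
\]
Apply Theorem \ref{t2} conditionally on $\epsilon$.

\textit{Part} (ii). Let $\psi$ act on vectors coordinatewise, and put $\Psi(w)=n^{-1}\sum_i\psi'(w_i)$. Fix $A>E|\epsilon_i|$ and $0<a<\min[E\psi'(\epsilon_i),\{E\psi^2(\epsilon_i)\}^{1/2}]$. Define
\[
G(w)=\frac{\min\{1,\Psi(w)_+/a,(2-\|w\|_{1,n}/A)_+\}}{a\vee\|\psi(w)\|_{2,n}},\qquad\lambda^0=G\Psi .
\]
Both functions are non-negative, bounded and Lipschitz for $\|\cdot\|_{1,n}$. The field $n^{-1/2}G\psi$ has norm at most one and divergence $n^{1/2}\lambda^0+O(n^{-1/2})$. By the divergence theorem, $\Delta(\lambda^0)=O(1/n)$.

Let $\lambda^1(w)=\sup\{\lambda^0(w-g):g\in\bigcup_jH_j\}$. On a ball of radius $K$, only those $g$ within $\|\cdot\|_{1,n}$-distance $K+2A$ of the centre contribute. They have a $\delta$-net of size $MC^s=e^{o(n)}$. So on that ball $\lambda^1$ exceeds the maximum of $e^{o(n)}$ translates of $\lambda^0$ by at most a fixed multiple of $\delta$. Parts (iii) and (iv) of Lemma \ref{l1} give $\Delta(\lambda^1)\to0$.

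Put $\lambda_n=\lambda^1\vee(1/\sigma_n)$, with $r=1$. Then $\Delta(\lambda_n)\to0$ by Lemma \ref{l1}(iv). Since $\sigma_n\le C$ wherever $\lambda^1>0$, we have $c\sigma_n\le1/\lambda_n\le\sigma_n$, and Condition \ref{c2} follows. Finally $\lambda_n(u)\ge\lambda^0(\epsilon)$, which converges in probability to $E\psi'(\epsilon_i)/\{E\psi^2(\epsilon_i)\}^{1/2}$. Apply Theorem \ref{t1} conditionally on $\epsilon$.

\textit{Part} (iii). The upper bound is part (i). For the lower bound we construct priors with small $J_n$.

\textit{Step} 1. Form $s$ disjoint groups of $B=\lfloor p/s\rfloor$ columns $X_j$ of $X$. Fix $0<\tau_0<\sigma$ and $\delta>0$, and put
\[
a=2(1+\delta)n^{-1}\log B\to0,\qquad\tau_k^2=\tau_0^2(1-a)^{-k}\quad(k=1,\dots,s).
\]
Choose an index $j_k$ uniformly from group $k$, independently over $k$ and of $X$. Give it the coefficient $a^{1/2}\tau_k$, and set the other coefficients to zero. Then $\tau_k^2=\tau_{k-1}^2+a\tau_k^2$ and $\tau_s^2\to\tau_0^2e^{2R(1+\delta)}$.

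\textit{Step} 2. We show that $u^0=g+\tau_0\xi$ reveals almost all the information in the indices. From $u^0$, $X$ and $j_{k+1},\dots,j_s$ one can compute
\[
w_k=u^0-\sum_{l>k}a^{1/2}\tau_lX_{j_l}=a^{1/2}\tau_kX_{j_k}+\tau_{k-1}\xi',
\]
where $\xi'$ is standard normal and independent of $j_k$ and of the columns in group $k$. Consider the statistics $X_j^\T w_k/\|w_k\|$ for $j$ in that group. For $j\ne j_k$ they are independent standard normal variables. For $j=j_k$ the statistic has the law of $a^{1/2}\|\xi\|+(1-a)^{1/2}\xi_0$, with $\xi_0$ an independent standard normal variable. It therefore equals $\{2(1+\delta)\log B\}^{1/2}\{1+o_P(1)\}$.

The largest statistic thus identifies $j_k$ with probability $1-o(1)$, uniformly in $k$. By Fano's inequality and the chain rule, the mutual information between $(j_1,\dots,j_s)$ and $u^0$ given $X$ is at least $\{1-o(1)\}s\log B=nR-o(n)$. Writing $h$ for differential entropy,
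\begin{equation}\label{ent}
h(u^0\mid X)\ge(n/2)\log(2\pi e\tau_0^2)+nR-o(n).
\end{equation}

\textit{Step} 3. Put $\gamma=\sigma^2-\tau_0^2$. Unconditionally $u=g+\sigma\xi$ has covariance $(\tau_s^2+\gamma)I$, so
\[
h(u\mid X)\le(n/2)\log\{2\pi e(\tau_s^2+\gamma)\}.
\]
By de Bruijn's identity, the derivative of entropy with respect to the variance of added normal noise is half the Fisher information, and this information does not increase as noise is added \cite{DCT}. Hence $\gamma J_n/2\le h(u\mid X)-h(u^0\mid X)$. With (\ref{ent}),
\[
\limsup J_n/n\le\gamma^{-1}\log(e^{2R\delta}+\gamma\tau_0^{-2}e^{-2R}).
\]
Insert this in (\ref{info}), and let $\delta\downarrow0$ and then $\tau_0\uparrow\sigma$. Every attainable variance satisfies $V\ge\sigma^2e^{2R}$. Inserting the same bound in (\ref{brown}) gives the lower bound on prediction risk stated after the theorem. \qed

\end{document}
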